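\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{obs}{Observation}

\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{example}{Example}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Mat}{Mat}

\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Tate}{\widehat{H}}

\title[The Singer conjecture for cubical manifolds]{The Singer conjecture for nonpositively curved cubical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

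\begin{abstract}
For any group acting properly and cocompactly on a CAT(0) cube complex, we show that the $L^2$-Betti numbers satisfy Morse inequalities in which each vertex contributes the $L^2$-Betti numbers of the right-angled Coxeter group of its link. The group need not be residually finite. We then prove a vanishing theorem for these local terms, using a ``two-sided'' cochain complex in characteristic two. Together the two results give the Singer conjecture for every closed nonpositively curved cubical manifold, in every dimension. The middle $L^2$-Betti number is a weighted sum of the top $\gamma$-coefficients of the vertex links, each of which is nonnegative.
\end{abstract}

\maketitle

\section{Introduction}

The $h$-polynomial of the Coxeter complex of a finite Coxeter group counts group elements by descents. In \cite{Petersen}, Petersen builds a two-sided companion to this complex, whose refined $h$-polynomial records left and right descents at once. Following Gessel, he conjectures that this polynomial has nonnegative ``$\gamma$-coefficients.''

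Conjectures of this shape have a geometric ancestor. Up to a sign and a power of two, the last $\gamma$-coefficient of an odd-dimensional flag sphere is the curvature at a vertex of a cubical manifold. Charney and Davis \cite{CD} predicted that this coefficient is nonnegative, and Gal \cite{Gal} extended the prediction to the other coefficients. The expected reason for the sign is itself a conjecture, due to Singer: the $L^2$-Betti numbers of a closed aspherical $n$-manifold vanish outside degree $n/2$. Our aim is to prove Singer's conjecture for all nonpositively curved cubical manifolds.

We first fix notation and recall what is classical. Davis's book \cite{Davis} and L\"uck's book \cite{Lueck} contain the background.

Let $L$ be a finite flag complex with vertex set $S$. We count the empty set as a face. The \emph{right-angled Coxeter group} of $L$ is
\[
 W_L=\langle\, S : s^2=1 \mbox{ for } s\in S,\ st=ts \mbox{ for } \{s,t\}\in L\,\rangle .
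\]
Its \emph{Davis complex} $\cD_L$ has one cube for each coset $wW_F$, where $W_F$ is the finite subgroup generated by a face $F$.

If $L$ has dimension $n-1$, its $h$-polynomial is $h(L;t)=\sum_{F\in L}t^{|F|}(1-t)^{n-|F|}$. We call $L$ a \emph{mod $2$ homology sphere} if the link of every face $F$ has the mod $2$ homology of a sphere of dimension $n-1-|F|$. In that case $h(L;t)$ is palindromic, and we write
\[
 h(L;t)=\sum_{i} \gamma_i(L)\,t^i(1+t)^{n-2i}.
\]

Now let a group $G$ act properly and cocompactly, by cubical automorphisms, on a CAT(0) cube complex $Y$. For a vertex $v$, let $G_v$ be its stabilizer and let $L_v$ be its link, which is a finite flag complex. Sums over $v$ run over representatives of the $G$-orbits of vertices. We write $b_j(G)$ for the $j$th $L^2$-Betti number and $\chi(G)$ for the orbifold Euler characteristic. The following facts can be found in \cite{CD,Davis,DO}.

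\begin{thm}\label{thm:known}
With $L$, $G$ and $Y$ as above, the following hold.
\begin{enumerate}
\item The Davis complex $\cD_L$ is a CAT(0) cube complex whose vertex links are copies of $L$, and $W_L$ acts on it properly and cocompactly.
\item If $\dim L=n-1$, then $\chi(W_L)=2^{-n}h(L;-1)$.
\item We have
\[
 \sum_j(-1)^jb_j(G)=\chi(G)=\sum_v \frac{\chi(W_{L_v})}{|G_v|}.
\]
\end{enumerate}
\end{thm}

Part (3) is a local formula for the alternating sum of the $L^2$-Betti numbers. We will show that the vertex links also control these numbers one at a time. Put
\[
 m_j=\sum_v \frac{b_j(W_{L_v})}{|G_v|}.
\]

\begin{thm}\label{thm:main}
Let $G$ act properly and cocompactly on a CAT(0) cube complex $Y$.
\begin{enumerate}
\item There is a polynomial $Q(t)$ with nonnegative coefficients such that
\[
 \sum_j m_jt^j=\sum_j b_j(G)t^j+(1+t)Q(t).
\]
In particular, $b_j(G)\leq m_j$ for every $j$.
\item If $H^i_c(\cD_{L_v};\FF)=0$ for all vertices $v$ and all $i\leq 2j$, then $b_j(G)=0$.
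\item Suppose every $L_v$ is a mod $2$ homology sphere of dimension $n-1$, as happens when $Y$ is an $n$-manifold. Then
\begin{enumerate}
\item $b_j(G)=0$ for all $j\neq n/2$, and
\item if $n=2r$, then $\gamma_r(L_v)\geq 0$ for every $v$, and
\[
 b_r(G)=\frac{1}{2^n}\sum_v\frac{\gamma_r(L_v)}{|G_v|}.
\]
\end{enumerate}
\end{enumerate}
\end{thm}

Part (3a), applied to a universal cover, is the Singer conjecture for closed nonpositively curved cubical manifolds. Nothing is assumed about the subgroups of $G$. In particular $G$ need not be residually finite, and the hyperplanes of $Y$ need not embed in any finite cover of $G\backslash Y$. (See Remark \ref{rem:nonrf}.) The case $Y=\cD_L$ is a conjecture of Davis and Okun \cite[Conjecture 0.4]{DO}, and the inequality in part (3b) is the Charney--Davis conjecture.

Earlier work has mostly concerned the case $Y=\cD_L$. Davis and Okun \cite{DO} proved it for $n\leq 4$, and showed that each odd dimension implies the next one. Okun and Schreve \cite{OS} extended this step to manifolds that can be cut into cells along a finite hierarchy of hypersurfaces. Avramidi, Okun and Schreve settled the case where $L$ is the barycentric subdivision of an odd-dimensional sphere \cite{AOS24}, and reduced a mod $2$ form of the problem to minimal flag triangulations \cite{AOS26}. They also showed that the mod $p$ form is false for odd $p$ \cite{AOS21}. A recent preprint \cite{OpenAI} proves the Singer conjecture for all closed aspherical $4$-manifolds. On the enumerative side, the Charney--Davis inequality for barycentric subdivisions follows from work of Karu \cite{Karu}.

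Our proof has a global half and a local half.

The global half is analytic. In the Morse theory of Bestvina and Brady \cite{BB}, as used by Jankiewicz, Norin and Wise \cite{JNW}, one chooses a side of each hyperplane and studies descending links. We replace that choice by a pair of complementary projections in a von Neumann algebra, and deform the coboundary operator in the manner of Witten \cite{Witten}. This cuts along all hyperplanes at once, so no hierarchy is needed.

The local half is algebraic. It compares ranks over division rings, in the spirit of \cite{Jaikin,AOS24}, and applies the squaring construction of Steenrod and Smith theory \cite{Bredon,Steenrod}. The idea that squaring in characteristic two can stand in for positivity comes from Papadakis and Petrotou \cite{PP}, though we do not use their theorem.

We proceed in the following order. Section \ref{sec:deform} proves part (1) of Theorem \ref{thm:main}. Section \ref{sec:module} constructs a module for $W_L$ in characteristic two, and Section \ref{sec:twosided} uses a two-sided complex to show that its cohomology vanishes in low degrees. Section \ref{sec:topology} deduces parts (2) and (3a). Section \ref{sec:faces} proves part (3b) and relates it to Eulerian polynomials.

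\section{A deformation of the cochain complex}\label{sec:deform}

In this section $G$ and $Y$ are as in Theorem \ref{thm:main}. We use three standard facts about hyperplanes \cite{Sageev}.
\begin{itemize}
\item Each hyperplane separates $Y$ into two half-spaces, written $\hs$ and $\hs^*$.
\item A $k$-cube meets exactly $k$ hyperplanes, and these cross pairwise.
\item The edges at a vertex are dual to distinct hyperplanes. Two of these hyperplanes cross if and only if the two edges span a square.
\end{itemize}

Let $\cH$ be the set of hyperplanes. Let $W_\cH$ be the right-angled Coxeter group with a generator $s_H$ for each $H\in\cH$, where two generators commute if their hyperplanes cross. For each $H$, name its half-spaces $\hs$ and $\hs^*$ in either order, and put $t_\hs=s_H$ and $t_{\hs^*}=-s_H$. These are elements of the group von Neumann algebra $\cN(W_\cH)$. The projections
\[
 p_\hs=\tfrac12(1+t_\hs)
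\]
satisfy $p_\hs+p_{\hs^*}=1$, and they commute when their hyperplanes cross.

For $g\in G$, the rule $t_\hs\mapsto t_{g\hs}$ permutes the elements of $W_\cH$ up to sign and fixes the identity. It therefore defines a trace-preserving action of $G$ on $\cN(W_\cH)$. Let $\cM$ be the crossed product, and let $\tau$ be its trace. It contains unitaries $u_g$ with
\[
 u_gu_h=u_{gh},\qquad u_gp_\hs u_g^{-1}=p_{g\hs},\qquad \tau(au_g)=0\ \mbox{ for } a\in\cN(W_\cH),\ g\neq 1.
\]

We let $\cM$ act on $L^2(\cM)$ on the left, and we take von Neumann dimensions with respect to the right action. The \emph{rank} of a map is the dimension of the closure of its image. The Betti numbers of a complex $(C,d)$ are $\dim C^j-\rank d^j-\rank d^{j-1}$.

Call a homomorphism $\pi$ from a group $\Gamma$ to the unitary group of $\cM$ \emph{regular} if $\tau(\pi(g))=0$ for all $g\neq 1$. Such a $\pi$ extends to a trace-preserving embedding of $\cN(\Gamma)$, so it preserves the ranks of matrices over $\mathbb{C}\Gamma$. This gives the following.

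\begin{obs}\label{obs:regular}
Suppose $\Gamma$ acts properly and cocompactly on a contractible cell complex, and $\pi$ is regular. Then the $\pi$-equivariant cochains with values in $L^2(\cM)$ form a complex with Betti numbers $b_j(\Gamma)$.
\end{obs}

Now we define the deformation. Let $C^k$ be the space of functions $f$ from the oriented $k$-cubes of $Y$ to $L^2(\cM)$ such that $f(-c)=-f(c)$ and $f(gc)=u_gf(c)$. This is a finitely generated Hilbert $\cM$-module.

If $c'$ is a facet of $c$, exactly one hyperplane meets $c$ and misses $c'$. Let $\hs(c,c')$ be the side of it that contains $c'$, and let $[c:c']=\pm1$ be the incidence number. For $z\in\mathbb{C}$, put $a_\hs=p_\hs+zp_{\hs^*}$ and
\[
 (d_zf)(c)=\sum_{c'}[c:c']\,a_{\hs(c,c')}\,f(c').
\]
This formula is equivariant, so $d_z$ maps $C^k$ to $C^{k+1}$. A face $c''$ of codimension two in $c$ lies in two facets $c_1$ and $c_2$. The two hyperplanes involved cross, so
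\begin{equation}\label{eq:flat}
 a_{\hs(c,c_1)}\,a_{\hs(c_1,c'')}=a_{\hs(c,c_2)}\,a_{\hs(c_2,c'')}.
\end{equation}
Hence $d_z^2=0$.

\subsection{The unit circle is global}

\begin{lem}\label{lem:circle}
If $|z|=1$, then $(C,d_z)$ has Betti numbers $b_j(G)$.
\end{lem}

\begin{proof}
In this case each $a_\hs$ is unitary. The cubical subdivision of $Y$ has a vertex for each cube $c$, an edge for each pair $(c,c')$, and a square for each pair $(c,c'')$. It is simply connected. By \eqref{eq:flat}, we can therefore choose unitaries $\theta(c)\in\cN(W_\cH)$ such that
\[
 \theta(c)\,a_{\hs(c,c')}=\theta(c')
\]
whenever $c'$ is a facet of $c$.

Put $\pi(g)=\theta(gc)\,u_g\,\theta(c)^{-1}$. Since $a_{g\hs}u_g=u_ga_\hs$, this does not change when $c$ is replaced by a facet. So it is independent of $c$, and it follows that $\pi$ is a homomorphism. It is regular because $\pi(g)\in\cN(W_\cH)u_g$.

The substitution $f(c)\mapsto\theta(c)f(c)$ carries $C$ to the $\pi$-equivariant cochains, and it carries $d_z$ to the ordinary coboundary. Now apply Observation \ref{obs:regular}.
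\end{proof}

\subsection{The origin is local}

\begin{lem}\label{lem:origin}
The complex $(C,d_0)$ has Betti numbers $m_j$.
\end{lem}

\begin{proof}
For a vertex $v$ of a cube $c$, let $p_{c,v}$ be the product of the $p_\hs$ over all half-spaces $\hs$ that contain $v$ and whose hyperplanes meet $c$. For fixed $c$ these are mutually orthogonal projections with sum $1$.

Let $c'$ be a facet of $c$, and let $\hs=\hs(c,c')$. Then $p_{c,v}\,p_\hs$ is zero if $v\notin c'$, and it equals $p_\hs\, p_{c',v}$ if $v\in c'$. Writing $f_v(c)=p_{c,v}f(c)$, we get
\begin{equation}\label{eq:local}
 (d_0f)_v(c)=\sum_{c'\ni v}[c:c']\,p_{\hs(c,c')}\,f_v(c').
\end{equation}
Thus $(C,d_0)$ is a direct sum of complexes $C_v$, one for each orbit of vertices. The complex $C_v$ consists of the $G_v$-equivariant functions $f_v$ on the oriented cubes containing $v$, subject to $f_v(c)\in p_{c,v}L^2(\cM)$.

Fix $v$ and write $L=L_v$. A vertex $s$ of $L$ is an edge of $Y$ at $v$. Let $\hs(s)$ be the side of its hyperplane that contains $v$. The hyperplanes dual to these edges generate a standard parabolic subgroup of $W_\cH$ isomorphic to $W_L$. Therefore
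\[
 \pi_v(s)=-t_{\hs(s)},\qquad \pi_v(g)=u_g\quad(g\in G_v)
\]
defines a regular homomorphism of $W_L\rtimes G_v$, and $p_{\hs(s)}=\frac12(1-\pi_v(s))$.

The group $W_L\rtimes G_v$ acts on $\cD_L$. The cubes $c_F$ at the base vertex of $\cD_L$ correspond to the cubes of $Y$ at $v$. They represent the $W_L$-orbits of cubes, and the stabilizer of $c_F$ in $W_L$ is $W_F$, with each $s\in F$ reversing orientation. So a $\pi_v$-equivariant cochain $\varphi$ on $\cD_L$ is the same thing as an element of $C_v$. Its coboundary takes the value
\[
 \sum_{s\in F}[c_F:c_{F-s}]\,(1-\pi_v(s))\,\varphi(c_{F-s})
\]
on $c_F$, which is twice the expression \eqref{eq:local}. By Observation \ref{obs:regular}, the Betti numbers of $C_v$ are
\[
 b_j(W_L\rtimes G_v)=b_j(W_L)/|G_v|. \qedhere
\]
\end{proof}

\subsection{Ranks can only drop at the origin}

\begin{lem}\label{lem:pencil}
Let $A_0$ and $A_1$ be bounded maps between two finitely generated Hilbert $\cM$-modules. If $A_0+zA_1$ has rank at most $\rho$ whenever $|z|=1$, then $A_0$ has rank at most $\rho$.
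\end{lem}

\begin{proof}
Fix $\epsilon>0$. Let $V$ be the spectral subspace of $|A_0|$ for $[\epsilon,\infty)$, and let $q$ be the orthogonal projection onto the closed subspace $A_0V$. Then $qA_0:V\to A_0V$ has a bounded inverse. So on $V$ we can write
\[
 q(A_0+zA_1)=qA_0(1+zT),
\]
where $T$ is a bounded endomorphism of $V$.

The kernels of $1+zT$ for distinct $z$ are linearly independent submodules of $V$. Their dimensions thus sum to at most $\dim V$, and all but countably many of them are zero. Hence $A_0+zA_1$ is injective on $V$ for some $z$ with $|z|=1$, which gives $\dim V\leq\rho$. As $\epsilon\to0$, $\dim V$ tends to the rank of $A_0$.
\end{proof}

Let $\rho_j(z)$ be the rank of $d_z$ on $C^j$. The ranks in a bounded complex are determined by the dimensions of its terms and its Betti numbers. By Lemma \ref{lem:circle}, $\rho_j(z)$ is therefore constant on the unit circle. Since $d_z$ is affine in $z$, Lemma \ref{lem:pencil} shows that $Q_j=\rho_j(1)-\rho_j(0)$ is nonnegative. Lemmas \ref{lem:circle} and \ref{lem:origin} now give
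\[
 m_j-b_j(G)=Q_j+Q_{j-1}.
\]
This proves part (1) of Theorem \ref{thm:main}.

\section{A generic module in characteristic two}\label{sec:module}

We turn to the local problem. Fix a finite flag complex $L$ with vertex set $S$, and write $W=W_L$. Let $K$ be a field of characteristic two, and let $U=KW$.

In terms of the elements $y_s=1+s$, the algebra $U$ has defining relations
\[
 y_s^2=0,\qquad y_sy_t=y_ty_s\quad\mbox{for }\{s,t\}\in L.
\]
These are homogeneous, so $U=\bigoplus_p U_p$ is graded, with each $y_s$ in degree one. For a face $F$, the subalgebra $KW_F$ has as a basis the products $y_I=\prod_{s\in I}y_s$ with $I\subseteq F$.

Because the characteristic is two, the rule
\begin{equation}\label{eq:tensor}
 y_s(m\otimes m')=y_sm\otimes m'+m\otimes y_sm'
\end{equation}
makes the tensor product of two $U$-modules into a $U$-module. This is \emph{not} the usual diagonal action of the group. Tensor products of modules will always carry the action \eqref{eq:tensor} unless we say otherwise.

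Call a module \emph{unipotent} if it is finite dimensional and every $y_s$ acts as zero on each composition factor. Call it \emph{locally free} if it is free over $KW_F$ for every face $F$. For example, $U$ is locally free. Each $KW_F$ is a finite dimensional local Hopf algebra. So local freeness passes to direct summands, to extensions, and to tensor products with arbitrary modules.

By a \emph{coefficient system} $\cI$ on a finite poset $P$ we mean a family of subspaces $\cI(x)$ of a fixed $K$-vector space, with $\cI(x)\supseteq\cI(x')$ for $x\leq x'$. Its cochain complex is
\[
 C^k(P;\cI)=\bigoplus_{x_0<\cdots<x_k}\cI(x_0),
\]
with the usual simplicial coboundary.

From now on $P$ is the poset of faces of $L$. A module $M$ gives the coefficient system
\[
 M(F)=\{m\in M: y_sm=0\mbox{ for all }s\in F\}.
\]
We write $C(M)$ for its cochain complex and $H^k(M)$ for the cohomology. A short exact sequence of locally free modules splits over each $KW_F$, so it gives a short exact sequence of complexes.

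The barycentric subdivision of $\cD_L$ is the order complex of the cosets $wW_F$, and $M(F)$ is the space of $W_F$-invariants. Hence $C(M)$ is the complex of equivariant $M$-valued cochains on this subdivision. In particular,
\begin{equation}\label{eq:top}
 H^k(U)=H^k_c(\cD_L;K),\qquad H^k(K[W/\Gamma])=H^k(\Gamma\backslash\cD_L;K),
\end{equation}
for any subgroup $\Gamma$ of finite index that acts freely.

Our modules will come from the algebra
\[
 \cA=\FF\langle a_s: s\in S\rangle\big/\big(a_sa_t+a_ta_s:\{s,t\}\in L\big).
\]
Let $\Lambda=\FF[e_s:s\in S]/(e_s^2)$, and let $\partial_s$ be the derivative with respect to $e_s$. For an $\cA$-module $E$, put
\[
 \Phi(E)=E\otimes_{\FF}\Lambda,\qquad y_s=a_s+e_s+a_s^2\partial_s .
\]
Then $y_s^2=a_s^2+a_s^2(e_s\partial_s+\partial_se_s)=0$, and $y_s$ commutes with $y_t$ when $\{s,t\}\in L$. So $\Phi(E)$ is a $W$-module. The construction is modeled on the way Davis and Januszkiewicz \cite{DJ} compare right-angled Artin and Coxeter groups.

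The goal of this section is the following result.

\begin{prp}\label{prp:module}
There are an algebraically closed field $K$ of characteristic two and a nonzero finite dimensional $K\otimes\cA$-module $E$ such that every indecomposable summand $M$ of $\Phi(E)$ has these properties.
\begin{enumerate}
\item The module $M$ is locally free.
\item If $N\to N''$ is a surjection of unipotent modules, then the map $H^j(M\otimes N)\to H^j(M\otimes N'')$ is surjective for every $j$.
\item The module $M\otimes M$ is unipotent.
\end{enumerate}
\end{prp}

\subsection{$\Phi(E)$ is locally free}

Fix a face $F$. The operators $y_s$ and $\partial_s$ for $s\in F$ satisfy the same relations as $e_s$ and $\partial_s$. Those relations present the full endomorphism algebra of $\FF[e_s:s\in F]/(e_s^2)$. It follows that $\Phi(E)$ is freely generated over $\FF W_F$ by
\[
 \bigcap_{s\in F}\ker\partial_s=E\otimes\FF[e_s:s\notin F]/(e_s^2).
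\]
This proves part (1) for every $E$.

It also shows that $y_F$ maps this subspace isomorphically onto $\Phi(E)(F)$. So $\Phi(\cA)(F)$ is a free right $\cA$-module of finite rank, and $\Phi(E)(F)=\Phi(\cA)(F)\otimes_\cA E$. We record the consequence.

\begin{obs}\label{obs:matrices}
There are integers $n_j$ and matrices $B_j$ over $\cA$, independent of $E$, such that $C^j(\Phi(E))=E^{n_j}$ and the coboundary is given by $B_j$.
\end{obs}

\subsection{Cohomology classes lift}

Let $\fl_m$ be the Lie algebra over $\FF$ generated by the $a_s$, subject to $[a_s,a_t]=0$ for $\{s,t\}\in L$ and to the vanishing of all brackets of more than $m$ generators. It is graded and finite dimensional. Its enveloping algebra $\cA_m$ is a quotient of $\cA$, and by the Poincar\'e--Birkhoff--Witt theorem it is a graded domain.

If $q\geq m$ is a power of two and $x\in\fl_m$, then $\ad(x^q)=(\ad x)^q=0$, so $x^q$ is central. As $x$ runs over a basis, these elements generate a central subalgebra over which $\cA_m$ is a finitely generated module. Let $K_m$ be the fraction field of this subalgebra. Extending scalars to $K_m$ embeds $\cA_m$ in a finite dimensional domain $D_m$, which is therefore a division algebra.

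\begin{lem}\label{lem:dominate}
Let $B$ be a matrix over $\cA_m$ that has rank $\rho$ over $D_m$. Let $E$ be a $K\otimes\cA_m$-module of finite dimension $k$, for any field $K$ of characteristic two. Then $B$ acts on copies of $E$ with rank at most $k\rho$.
\end{lem}

\begin{proof}
Put $\cA'=K\otimes\cA_m$. As above, $\cA'$ is a graded domain, and inverting central elements gives a division ring $D'$. A square matrix over $\cA'$ that is injective on columns over $\cA'$ is invertible over $D'$, by clearing denominators.

Choose a basis of $E$, and let $x_E\in\Mat_k(K)$ be the matrix of $x\in\fl_m$. The rule $x\mapsto x_E+x\cdot 1$ defines a homomorphism $\psi:\cA_m\to\Mat_k(\cA')$. If $f\neq0$ has top homogeneous component $f'$, then $\psi(f)$ has top component $f'\cdot1$. So $\psi(f)$ is injective, and hence invertible over $D'$. Therefore $\psi$ extends to $D_m$. Since $B$ factors through $D_m^{\,\rho}$, the matrix $\psi(B)$ has rank at most $k\rho$ over $D'$.

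The degree zero component of $\psi(B)$ is the matrix by which $B$ acts on copies of $E$. Take a nonsingular square submatrix of that component. The corresponding submatrix of $\psi(B)$ is injective, as we see from terms of lowest degree. So it is invertible over $D'$, and its size is at most $k\rho$.
\end{proof}

Applying Lemma \ref{lem:dominate} to the $\cA_{m+1}$-module $D_m$ shows that the rank of $B_j$ over $D_m$ is nondecreasing in $m$. It is also a bounded integer. We may thus \emph{fix} $m$ so that every $B_j$ has its largest possible rank $r_j$. Let $K$ be an algebraic closure of $K_m$, and let
\[
 E=K\otimes_{K_m}D_m.
\]
By Observation \ref{obs:matrices},
\[
 \dim H^j(\Phi(E))=(n_j-r_j-r_{j-1})\dim E.
\]

Let $N$ be unipotent. Make $E\otimes N$ into an $\cA$-module by letting $a_s$ act as $a_s\otimes1+1\otimes y_s$. The square of this operator is $a_s^2\otimes1$, so
\[
 \Phi(E)\otimes N=\Phi(E\otimes N).
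\]
All long enough brackets of the generators vanish on both $E$ and $N$. So $E\otimes N$ is an $\cA_{m'}$-module for some $m'$. Lemma \ref{lem:dominate} and the choice of $m$ give
\[
 \dim H^j(\Phi(E)\otimes N)\geq\dim N\cdot\dim H^j(\Phi(E)).
\]
The reverse inequality holds because $\Phi(E)\otimes N$ has a filtration with $\dim N$ factors, each isomorphic to $\Phi(E)$. So we have equality.

Now let $0\to N'\to N\to N''\to0$ be an exact sequence of unipotent modules. In the exact sequence
\[
 H^j(\Phi(E)\otimes N')\to H^j(\Phi(E)\otimes N)\to H^j(\Phi(E)\otimes N''),
\]
the middle dimension is the sum of the outer two. The second map is therefore onto. This property passes to direct summands of $\Phi(E)$, which proves part (2).

\subsection{Tensor squares are unipotent}

Let $\mathfrak{k}$ be the Lie algebra of operators on $\Phi(E)$ generated by the $y_s$. We claim that $\mathfrak{k}$ is nilpotent.

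For $I\subseteq S$, write $\partial_I=\prod_{s\in I}\partial_s$. Let $V_p$ be the span of the operators $x\partial_I$, where $x\in\fl_m$ is homogeneous and $\deg x-|I|=p$. Then $V_p=0$ for $p>m$. In characteristic two we have $[a^2,x]=[a,[a,x]]$. Hence, for $s\neq t$,
\[
 [y_s,y_t]=[a_s,a_t]+[a_s^2,a_t]\partial_s+[a_s,a_t^2]\partial_t+[a_s^2,a_t^2]\partial_s\partial_t\in V_2 .
\]
Likewise, for $x\partial_I\in V_p$,
\[
 [y_s,x\partial_I]=[a_s,x]\partial_I+x[e_s,\partial_I]+[a_s^2,x]\partial_s\partial_I\in V_{p+1},
\]
since $[e_s,\partial_I]$ is $\partial_{I-s}$ for $s\in I$ and zero otherwise. This proves the claim.

Let $M$ be an indecomposable summand of $\Phi(E)$, and let $x\in\mathfrak{k}$. If $q$ is a large power of two, then $x^q$ commutes with every $y_s$. So $x^q$ is an endomorphism of the indecomposable module $M$, and it has a single eigenvalue there. Thus $x$ also has a single eigenvalue $\lambda$ on $M$.

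By \eqref{eq:tensor}, $x$ acts on $M\otimes M$ as $x\otimes1+1\otimes x$. The only eigenvalue of this operator is $\lambda+\lambda=0$. By Engel's theorem, $M\otimes M$ is unipotent. The proof of Proposition \ref{prp:module} is complete.

\section{A two-sided cochain complex}\label{sec:twosided}

For a module $M$, let $\Xi(M)$ be the cochain complex of the poset $P\times P$ with the coefficient system
\[
 (F,F')\mapsto M(F)\otimes M(F').
\]
It has an involution $\sigma$ that exchanges the two factors of the poset and the two factors of the tensor product. Petersen's complex is likewise indexed by pairs of parabolic subgroups, and there the exchange of sides accounts for a symmetry of the $h$-polynomial \cite[Section 5]{Petersen}. Here we will use it to square cohomology classes.

\subsection{Tate cohomology}

Let $C$ be a bounded complex of $K$-vector spaces with an involution $\sigma$. The operator $d+1+\sigma$ on $\bigoplus_kC^k$ squares to zero. Its homology is the \emph{Tate cohomology} $\Tate(C)$. A short exact sequence of complexes with involution gives an exact triangle of Tate cohomology groups.

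We have $\Tate(C)=0$ in two situations.
\begin{itemize}
\item If $C$ is acyclic, we can remove the highest component of a cycle by adding a boundary, and repeat.
\item If every $C^k$ is free over $K[\sigma]$, then $1+\sigma$ has equal kernel and image, and we can remove the lowest component instead.
\end{itemize}
By the first of these and a mapping cone, an equivariant quasi-isomorphism induces an isomorphism on $\Tate$.

Say that a class in $\Tate(C)$ has \emph{height at most $k$} if it comes from the subcomplex
\[
 \cdots\to C^{k-2}\to C^{k-1}\to\ker(d^k)\to0 .
\]
Equivariant chain maps preserve this property. A quasi-isomorphism restricts to a quasi-isomorphism of these subcomplexes, so it induces a bijection on classes of height at most $k$. If $H^i(C)=0$ for all $i\leq k$, then the subcomplex is acyclic, and every class of height at most $k$ is zero.

\begin{lem}\label{lem:square}
Let $u$ be a cocycle of degree $j$ in a bounded complex $C$, and let $\sigma$ exchange the factors of $C\otimes C$. Then $u\otimes u$ defines a class of height at most $2j$ in $\Tate(C\otimes C)$. This class is nonzero if $u$ is not a coboundary.
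\end{lem}

\begin{proof}
The element $u\otimes u$ is a $\sigma$-invariant cocycle of degree $2j$, which gives the first statement. If $u$ is not a coboundary, choose a functional $\lambda$ on $C^j$ that kills the coboundaries and has $\lambda(u)=1$. Then $\lambda\otimes\lambda$ vanishes on the image of $d+1+\sigma$, and it takes the value $1$ on $u\otimes u$.
\end{proof}

\subsection{$\Xi$ detects squares}

There are two equivariant chain maps
\[
 C(M)\otimes C(M)\xleftarrow{\ \nabla\ }\Xi(M)\xrightarrow{\ \Delta\ }C(M\otimes M),
\]
both natural in $M$.

The map $\nabla$ is the dual of the shuffle map. Given chains $\alpha$ and $\beta$ in $P$, it sums a cochain over the maximal chains of the product $\alpha\times\beta$. These form the staircase triangulation of a product of two simplices. Every simplex in the interior of that product begins at $(\min\alpha,\min\beta)$, so the coefficient space is constant on the interior. Filtering by the dimension of the product cells shows that $\nabla$ is a quasi-isomorphism.

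The map $\Delta$ restricts a cochain to the diagonal copy of $P$. It then uses the inclusions $M(F)\otimes M(F)\subseteq(M\otimes M)(F)$, which hold by \eqref{eq:tensor}.

\begin{prp}\label{prp:detect}
If $M$ is locally free, then $\Delta$ is injective on Tate cohomology.
\end{prp}

\begin{proof}
Define two coefficient systems on $P$ by
\[
 \cI(F)=M(F)\otimes M(F),\qquad \cJ(F)=\bigcap_{s\in F}\ker(y_s\otimes y_s).
\]
Since $y_s\otimes y_s=(y_s\otimes1)(y_s\otimes1+1\otimes y_s)$, we have $(M\otimes M)(F)\subseteq\cJ(F)$. So there are equivariant maps
\[
 \Xi(M)\longrightarrow C(P;\cI)\longrightarrow C(M\otimes M)\longrightarrow C(P;\cJ),
\]
and the first two compose to $\Delta$. It suffices to show that the composite of all three is an isomorphism on $\Tate$.

The first map is onto. Its kernel consists of the cochains supported on chains that do not lie in the diagonal. The involution fixes no such chain, so each term of the kernel is free over $K[\sigma]$. Thus the first map is an isomorphism on $\Tate$.

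The composite of the other two maps is the inclusion $C(P;\cI)\subseteq C(P;\cJ)$. Fix a face $F$, and choose a basis $\{m_a\}$ of $M$ over $KW_F$. The tensors
\[
 y_Im_a\otimes y_Jm_b,\qquad I,J\subseteq F,
\]
form a basis of $M\otimes M$. Those with $I\cup J=F$ span $\cJ(F)$, and those with $I=J=F$ span $\cI(F)$. The quotient $\cJ(F)/\cI(F)$ therefore has a basis of tensors with $I\neq J$, which $\sigma$ permutes freely. So this inclusion is also an isomorphism on $\Tate$.
\end{proof}

\subsection{Consequences of squaring}

\begin{thm}\label{thm:vanish}
Let $E$ be as in Proposition \ref{prp:module}. If $H^i_c(\cD_L;\FF)=0$ for all $i\leq2j$, then $H^j(\Phi(E))=0$.
\end{thm}

\begin{proof}
Let $M$ be an indecomposable summand of $\Phi(E)$, and let $u\in C^j(M)$ be a cocycle. We will show that $u$ is a coboundary.

\emph{Step 1: lifting $u$.} Put
\[
 \widehat{U}=\prod_pU_p,\qquad \widehat{M}=M\otimes\widehat{U}=\varprojlim M\otimes(U/U_{>p}).
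\]
Each $U/U_{>p}$ is unipotent, and $U/U_{>0}=K$. The maps in the tower $C(M\otimes U/U_{>p})$ are onto on cochains by local freeness. They are onto on cohomology by Proposition \ref{prp:module}(2), and hence they are onto on cocycles. So $u$ lifts to a cocycle $\hat u\in C^j(\widehat{M})$.

\emph{Step 2: a module with no low cohomology.} Put
\[
 \widehat{V}=\prod_p(U\otimes U)_p,\qquad T=(M\otimes M)\otimes\widehat{V}.
\]
We claim that $H^i(T)=0$ for $i\leq2j$.

By \eqref{eq:top}, $H^i(U)=0$ in this range. The module $U\otimes(U/U_{>p})$ has a finite filtration with factors $U$, so its cohomology vanishes in the same range. Its cochain complex is graded, and it agrees with $C(U\otimes U)$ in all degrees of the grading below $p$. So $H^i(U\otimes U)=0$. The complex $C(\widehat{V})$ is the product of the graded components of $C(U\otimes U)$, and hence $H^i(\widehat{V})=0$.

The graded module $U\otimes U$ is free over each $KW_F$, so it has a homogeneous basis. Since $KW_F$ is finite dimensional, it follows that $\widehat{V}$ is locally free. By Proposition \ref{prp:module}(3), $T$ has a finite filtration with factors $\widehat{V}$. The claim follows.

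\emph{Step 3: squaring.} Let $\sigma$ act on $T$ by exchanging the two copies of $M$ and the two copies of $U$. The tensor square of the map $\widehat{M}\to M$ factors equivariantly as
\[
 \widehat{M}\otimes\widehat{M}\to T\to M\otimes M.
\]
We obtain a commutative diagram
\[
\begin{array}{ccccc}
 \Tate\big(C(\widehat{M})\otimes C(\widehat{M})\big)&\xleftarrow{\ \cong\ }&\Tate\big(\Xi(\widehat{M})\big)&\longrightarrow&\Tate\big(C(T)\big)\\[3pt]
 \big\downarrow&&\big\downarrow&&\big\downarrow\\[3pt]
 \Tate\big(C(M)\otimes C(M)\big)&\xleftarrow{\ \cong\ }&\Tate\big(\Xi(M)\big)&\longrightarrow&\Tate\big(C(M\otimes M)\big).
\end{array}
\]
The class of $\hat u\otimes\hat u$ has height at most $2j$, and so does its image in the upper right corner. That image is zero by Step 2. Hence the class of $u\otimes u$ maps to zero in the lower right corner. By Proposition \ref{prp:detect} it was already zero, and by Lemma \ref{lem:square}, $u$ is a coboundary.
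\end{proof}

\section{Topology}\label{sec:topology}

We now pass from characteristic two to $L^2$-Betti numbers, and we prove parts (2) and (3a) of Theorem \ref{thm:main}.

For $p\geq1$, let $\Gamma_p$ be the group of all $w\in W$ such that $w-1\in U_{>p}$. These normal subgroups are nested, and their intersection is trivial. Each quotient $W/\Gamma_p$ is a finite $2$-group, since it acts faithfully and unipotently on a finite dimensional vector space over $\FF$. Also $\Gamma_1$ is the kernel of the map $W\to(\mathbb{Z}/2)^S$, so it acts freely on $\cD_L$. Put
\[
 \beta_j(p)=\frac{\dim H^j(\Gamma_p\backslash\cD_L;\FF)}{[W:\Gamma_p]}.
\]

L\"uck's approximation theorem \cite{LueckApprox} says that the corresponding ratios with rational coefficients converge to $b_j(W)$. Rational Betti numbers are at most mod $2$ Betti numbers, so
\begin{equation}\label{eq:approx}
 b_j(W)\leq\liminf_p\beta_j(p).
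\end{equation}

\begin{prp}\label{prp:growth}
If $H^i_c(\cD_L;\FF)=0$ for all $i\leq2j$, then $\beta_j(p)\to0$, and hence $b_j(W)=0$.
\end{prp}

\begin{proof}
Let $E$ be as in Proposition \ref{prp:module}, and let $a_s$ act on $E[t]$ as $ta_s$. By Observation \ref{obs:matrices}, $C(\Phi(E[t]))$ is a complex of finitely generated free $K[t]$-modules. At $t=1$ it is exact in degree $j$, by Theorem \ref{thm:vanish}. So its $j$th cohomology is a torsion module.

Put $N_k=\Phi(E[t]/t^kE[t])$. The universal coefficient theorem over $K[t]$ shows that $\dim H^j(N_k)$ is bounded as $k$ grows, while $\dim N_k\to\infty$. Give $t$ and each $e_s$ degree one. Then $y_s$ raises degrees in $N_k$ by one, so $\Gamma_p$ acts trivially on $N_k$ for large $p$.

For such $p$, consider $K[W/\Gamma_p]\otimes N_k$ with the \emph{usual} diagonal action of the group. It is a direct sum of $\dim N_k$ copies of $K[W/\Gamma_p]$. Since $W/\Gamma_p$ is a $2$-group, it also has a filtration with $[W:\Gamma_p]$ factors, each isomorphic to the locally free module $N_k$. By \eqref{eq:top},
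\[
 \beta_j(p)\leq\frac{\dim H^j(N_k)}{\dim N_k}.
\]
The right side tends to zero with $k$.
\end{proof}

Proposition \ref{prp:growth} and part (1) of Theorem \ref{thm:main} together give part (2).

Next suppose that $L$ is a flag mod $2$ homology sphere of dimension $n-1$. Then $\cD_L$ is a contractible mod $2$ homology $n$-manifold. Poincar\'e duality gives $H^i_c(\cD_L;\FF)\cong H_{n-i}(\cD_L;\FF)$, which is zero for $i<n$. So $\beta_j(p)\to0$ for $j<n/2$.

Poincar\'e duality for the compact quotients gives $\beta_j(p)=\beta_{n-j}(p)$. By \eqref{eq:approx},
\begin{equation}\label{eq:racg}
 b_j(W_L)=0\quad\mbox{for all }j\neq n/2.
\end{equation}
Under the hypothesis of part (3) we thus have $m_j=0$ for $j\neq n/2$, and part (1) gives part (3a).

\begin{rem}
The hypothesis of part (2) can be checked on the links themselves. By a formula of Davis \cite[Chapter 8]{Davis}, $H^i_c(\cD_L;\FF)$ is a direct sum of copies of the groups $\widetilde{H}^{i-1}(L-F;\FF)$. Here $F$ is a face, and $L-F$ is obtained by deleting its vertices. The bound $2j$ cannot be lowered. If $L$ is a join of $j$ pentagons, then $H^i_c(\cD_L;\FF)=0$ for $i<2j$, but $b_j(W_L)=4^{-j}$.
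\end{rem}

\begin{rem}\label{rem:nonrf}
We took finite covers only for the groups $W_{L_v}$, and never for $G$. This matters because a compact nonpositively curved square complex $X$ can have an infinite simple fundamental group \cite{BM}. Such groups also occur inside the fundamental groups of closed nonpositively curved cubical manifolds of any dimension $n\geq4$. We only sketch the reason, since none of our results depends on it.

Thicken $X$ to a compact $n$-manifold with one handle for each cell, so that the hyperplanes thicken to transverse hypersurfaces. Take a flag triangulation of the boundary in which the boundaries of these hypersurfaces are full subcomplexes, and apply Davis's reflection group trick \cite[Chapter 11]{Davis}. The hypersurfaces and the mirrors cut the resulting closed manifold into simple cells with flag nerves. The dual cubulation is nonpositively curved, and its fundamental group retracts onto $\pi_1(X)$.
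\end{rem}

\section{Face enumeration}\label{sec:faces}

Let $L$ be a flag mod $2$ homology sphere of dimension $n-1$, with $n=2r$. By \eqref{eq:racg} and Theorem \ref{thm:known},
\[
 b_r(W_L)=(-1)^r\chi(W_L)=\frac{(-1)^rh(L;-1)}{2^n}=\frac{\gamma_r(L)}{2^n}.
\]
The left side is a dimension, so $\gamma_r(L)\geq0$.

Under the hypothesis of part (3), the only $m_j$ that can be nonzero is $m_r$. This forces $Q(t)=0$ in part (1), so $b_r(G)=m_r$. We have now proved part (3b), and with it all of Theorem \ref{thm:main}.

We close by returning to Eulerian polynomials.

\begin{example}
Let $(W,S)$ be a Coxeter system, not necessarily right-angled. Its nerve $L$ consists of the sets $T\subseteq S$ for which $W_T$ is finite. Suppose $L$ is a flag triangulation of a sphere of dimension $2r-1$.

The Davis complex of $W$ has a cubical structure whose vertices are the cosets $wW_T$, for $T\in L$, and whose cubes are the intervals between them. The vertex $W_T$ has stabilizer $W_T$. Its link is the join of $\lk_L(T)$ with the Coxeter complex of $W_T$. Both of these are flag, so the cube complex is CAT(0), and Theorem \ref{thm:main} applies.

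Now recall from \cite{Petersen} that the two-sided Eulerian polynomial of a finite Coxeter group $W_T$ has an expansion
\[
 W_T(x,y)=\sum_{a,b}\gamma^{W_T}_{a,b}\,(xy)^a(x+y)^b(1+xy)^{|T|-2a-b}.
\]
The $h$-polynomial of the Coxeter complex is $W_T(1,y)$. Its value at $y=-1$ is $(-1)^a\gamma^{W_T}_{a,0}$ if $|T|=2a$, and it is zero if $|T|$ is odd. Since $h$-polynomials multiply under joins, the only $L^2$-Betti number of $W$ that can be nonzero is
\[
 b_r(W)=\frac{1}{4^r}\sum_{a=0}^r\ \sum_{\substack{T\in L\\ |T|=2a}}\frac{\gamma^{W_T}_{a,0}\;\gamma_{r-a}(\lk_L(T))}{|W_T|}.
\]

For instance, take the reflection group of a polygon with $k\geq4$ sides and angles $\pi/l_1,\ldots,\pi/l_k$. The dihedral group of order $2l$ has $\gamma_{1,0}=2l-4$, and we find
\[
 b_1(W)=\frac14\Big(k-4+\sum_i\frac{2l_i-4}{2l_i}\Big)=\frac k2-1-\sum_i\frac1{2l_i},
\]
in agreement with the Gauss--Bonnet theorem.
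\end{example}

\begin{rem}
The example uses only one coefficient of each two-sided Eulerian polynomial. Our argument makes no claim about the other coefficients, or about the numbers $\gamma_i(L)$ with $i<n/2$. It also does not cover Coxeter groups whose nerve is not flag, since their standard cubical structure is not CAT(0).
\end{rem}

\end{document}
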